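\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dd}{\mathrm d}
\newcommand{\II}{\mathrm{II}}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Forced oscillations without growth restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth superquadratic Hamiltonian system on $\R^{2n}$ has infinitely many periodic solutions under a generic continuous periodic forcing. The only hypothesis is the Ambrosetti--Rabinowitz condition. For generic forcing, this removes the growth restriction from a theorem of Bahri and Berestycki. Floer homology shows that a system whose periodic solutions form a bounded set has total fixed point index zero. A very small friction changes this index to one and thereby creates large closed trajectories, which we make persistent by a maximum principle for Lagrangian immersions. For arbitrary smooth forcing, we replace the growth restriction by a weaker condition on the Gromov width of the energy sublevels. Whether that condition can also be dropped remains open.
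\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A superquadratic Hamiltonian system oscillates faster and faster as its energy grows. One therefore expects a periodic external force to resonate with it at infinitely many energies. To be precise, let $J$ denote multiplication by $i$ on $\R^{2n}=\mathbb C^n$, let $S^1=\R/\mathbb Z$, and consider
\begin{equation}\label{forced}
\dot z=J\nabla H(z)+f(t),\qquad f\colon S^1\to\R^{2n}.
\end{equation}
Throughout, $H\colon\R^{2n}\to\R$ is smooth and \emph{superquadratic} in the sense of Ambrosetti and Rabinowitz \cite{AR73}: there are $\mu>2$ and $r_0>0$ with
\begin{equation}\label{AR}
0<\mu H(z)\le\langle z,\nabla H(z)\rangle\qquad\text{for }|z|\ge r_0.
\end{equation}
A \emph{forced oscillation} is a $1$-periodic solution of \eqref{forced}. Any other period reduces to this one by rescaling time. A forced oscillation is \emph{nondegenerate} if the linearized equation along it has no nonzero $1$-periodic solution. Boundedness of a set of loops always refers to the supremum norm $\|\cdot\|$.

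\medskip\noindent\textbf{Growth restrictions.}
For $f=0$, Rabinowitz showed that \eqref{AR} alone yields an unbounded sequence of $1$-periodic solutions \cite{Rab83}. His proof uses the invariance of the action functional under time shifts, and a forcing term destroys this symmetry. Bahri and Berestycki \cite{BB84a} recovered infinitely many solutions for every $f$ of class $C^1$, under the additional assumption
\begin{equation}\label{BB}
C^{-1}|z|^{p+1}-C\le H(z)\le C|z|^{q+1}+C,\qquad 1<p\le q<2p+1.
\end{equation}
The inequality $q<2p+1$ makes the loss of symmetry small compared with the gaps between the critical values of the unforced problem. This perturbative method was developed further by Long \cite{Lon90}. For second order systems $\ddot x+\nabla V(x)=f(t)$, no upper growth bound is required \cite{BB84b}.

This leaves the question whether \eqref{AR} suffices for general first order systems. To our knowledge, for $n\ge2$ and large $f$, it is not even known to give a single forced oscillation.

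\medskip\noindent\textbf{Generic forcing.}
Our main result answers the question for generic $f$. The closest precedent we know is Bahri's generic multiplicity theorem for semilinear elliptic equations with a subcritical power nonlinearity \cite{Bah81}. Here $H$ may grow arbitrarily fast, and at unrelated rates in different directions.

\begin{bigthm}\label{generic}
Let $H$ satisfy \eqref{AR}. There is a dense $G_\delta$ subset of $C^0(S^1,\R^{2n})$ such that, for every $f$ in it, \eqref{forced} has an unbounded sequence of nondegenerate forced oscillations.
\end{bigthm}

\medskip\noindent\textbf{Arbitrary forcing.}
For a prescribed $f$ we obtain a criterion in terms of symplectic size. Write $\Omega_E=\{H\le E\}$. Let $w(E)$ be the Gromov width of its interior, that is, the supremum of $\pi r^2$ over all symplectically embedded balls of radius $r$. Set
\[
R_f(E):=\max\bigl\{|\langle Jf(t),z\rangle| : t\in S^1,\ z\in\Omega_E\bigr\}.
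\]

\begin{bigthm}\label{width}
Let $H$ satisfy \eqref{AR} and let $f$ be smooth. If
\[
\liminf_{E\to\infty}\frac{R_f(E)}{w(E)}=0,
\]
then the forced oscillations of \eqref{forced} form an unbounded set.
\end{bigthm}

Under \eqref{BB} we have $R_f(E)\lesssim E^{1/(p+1)}$ and $w(E)\gtrsim E^{2/(q+1)}$. So, for smooth data, Theorem~\ref{width} contains the theorem of Bahri and Berestycki, and it is strictly more general. For example, write $z=x+iy$ and suppose that $H$ satisfies \eqref{AR} and is comparable at infinity to $|x|^\alpha+|y|^\beta$, with $2<\alpha\le\beta$. Then $R_f(E)\lesssim E^{1/\alpha}$, while a rescaling $(x,y)\mapsto(sx,y/s)$ gives $w(E)\gtrsim E^{1/\alpha+1/\beta}$. Thus Theorem~\ref{width} applies to all such exponents, whereas \eqref{BB} requires $\beta<2\alpha$.

We do not prove that \eqref{AR} suffices for \emph{every} $f$. Theorem~\ref{generic} gives no information about an individual forcing, and the criterion of Theorem~\ref{width} can fail when the sublevels are long and symplectically thin.

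\medskip\noindent\textbf{Structure of the proof.}
Theorem~\ref{generic} follows from three statements about smooth forcing and the Baire category theorem. Step~1 describes a system with no large forced oscillations. Step~2 uses this description to produce a large forced oscillation for a nearby forcing. Step~3 makes that solution nondegenerate. Theorem~\ref{width} is proved at the end of Step~1.

\medskip\noindent\textbf{Floer homology, Step 1.}
For smooth $f$, the flow of \eqref{forced} is complete. Denote its time-one map by $\phi$. The vanishing of the symplectic homology of $\R^{2n}$ has the following consequence.

\begin{theorem}\label{index}
Let $f$ be smooth, and assume that the set of forced oscillations is bounded. Then $\phi$ has fixed point index zero on every bounded open set containing all its fixed points.
\end{theorem}

\medskip\noindent\textbf{Friction, Step 2.}
At energy $E$, the forcing changes the energy by $O(E^{1/\mu})$ in one period. A friction coefficient of order $E^{1/\mu-1}$ is therefore enough to push a sublevel into itself, which makes the index equal to one. The corresponding friction force has size $O(E^{2/\mu-1})$, and this tends to zero because $\mu>2$. Comparison with Theorem~\ref{index} gives the next result.

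\begin{theorem}\label{friction}
For every smooth $f$ there are numbers $\kappa_j\ge0$ and $1$-periodic solutions $z_j$ of
\begin{equation}\label{damped}
\dot z=J\nabla H(z)+f(t)-\kappa z,\qquad \kappa=\kappa_j,
\end{equation}
such that $\min_tH(z_j(t))\to\infty$ and $\kappa_j\|z_j\|\to0$.
\end{theorem}

In particular, $z_j$ solves \eqref{forced} exactly for the forcing $f-\kappa_jz_j$, and these forcings converge uniformly to $f$. Artificial friction is a classical device in the bifurcation theory of autonomous Hamiltonian systems; see Alexander and Yorke \cite{AY78}.

\medskip\noindent\textbf{Lagrangian immersions, Step 3.}
The solutions from Step~2 might disappear under perturbation, and the Sard--Smale theorem does not exclude this. We use the variational structure to show that some perturbation makes a solution nondegenerate. The action of a solution is defined in \eqref{action} below.

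\begin{theorem}\label{persist}
Let $f$ be smooth, and assume that \eqref{forced} has a forced oscillation of action greater than $N$. Then there are smooth forcings, arbitrarily $C^\infty$-close to $f$, that have a nondegenerate forced oscillation of action greater than $N$.
\end{theorem}

\section{Step 1: Floer homology}

Fix a smooth $f$ and put $g=-Jf$. Then \eqref{forced} is the Hamiltonian system $\dot z=J\nabla H_t(z)$ with
\[
H_t(z):=H(z)+\langle g(t),z\rangle.
\]
For a time-periodic Hamiltonian $K$, we define
\begin{equation}\label{action}
\mathcal A_K(z):=\int_0^1\Bigl(\tfrac12\langle Jz,\dot z\rangle-K_t(z)\Bigr)\dd t,
\qquad
DK_t:=\tfrac12\langle z,\nabla K_t\rangle-K_t .
\end{equation}
A $1$-periodic orbit $z$ of $K$ has action $\mathcal A_K(z)=\int_0^1DK_t(z)\,\dd t$. The set of these actions is denoted by $\Spec(K)$.

\medskip\noindent\textbf{Energy estimates.}
Integrating \eqref{AR} along rays gives $H(sz)\ge s^\mu H(z)$ for $s\ge1$ and $|z|\ge r_0$. Hence, for large $E$,
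\begin{equation}\label{radius}
R(E):=\max_{\Omega_E}|z|=O(E^{1/\mu}),\qquad \Omega_{2E}\subset2\,\Omega_E .
\end{equation}
Fix $\nu$ with $2<\nu<\min\{\mu,4\}$, and set
\[
\theta:=\nu/2-1\in(0,1),\qquad c:=\theta/4 .
\]
At infinity we have $DH\ge(\mu/2-1)H$ and $|z|^\nu=o(H)$. Therefore, outside a compact set,
\begin{equation}\label{basic}
\tfrac34H\le H_t\le\tfrac54H,\qquad H_t\ge|z|^\nu+1,\qquad DH_t\ge\theta H .
\end{equation}
We always take $E$ so large that \eqref{basic} holds outside the interior of $\Omega_{E/2}$.

\begin{lemma}\label{energy}
For large $E$, a solution of \eqref{forced} that lies in $\Omega_{E/2}$ at time $t_0$ stays in the interior of $\Omega_E$ for $|t-t_0|\le1$.
\end{lemma}

\begin{proof}
Along a solution, $\frac{\dd}{\dd t}H_t(z)=\langle\dot g,z\rangle$. As long as the solution remains in $\Omega_E$ and $|t-t_0|\le1$, this gives
\[
|H(z(t))-H(z(t_0))|\le(2\|g\|+\|\dot g\|)\,R(E).
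\]
By \eqref{radius}, the right-hand side is less than $E/2$ for large $E$.
\end{proof}

Thus the flow is complete. Moreover, a forced oscillation that is not contained in $\Omega_E$ avoids $\Omega_{E/2}$, and so has action at least $\theta E/2$. It follows that the forced oscillations of action at most a given number form a compact subset of $C^1(S^1,\R^{2n})$.

\medskip\noindent\textbf{Filtered Floer homology.}
Let $\mathcal H$ be the set of smooth Hamiltonians on $S^1\times\R^{2n}$ that equal $|z|^\nu$ outside a compact set. For $K\in\mathcal H$, orbits of bounded action lie in a compact set, and $\Spec(K)$ is closed and nowhere dense; compare \cite[Ch.~5]{HZ94}.

For $a\notin\Spec(K)$, let $\HF^a(K)$ be the Floer homology over $\mathbb Q$ in actions below $a$. To define it, one makes $K$ an affine function of $|z|^2$ with nonresonant slope beyond a very large radius, and perturbs to achieve nondegeneracy. By the maximum principle, the result does not depend on the radius. For $a\in\Spec(K)$, take the direct limit from below. We use the following standard properties \cite{FH94,Vit99,BPS03,SZ92}.

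\begin{itemize}
\item[(F1)] Whenever $K+a\le K'+a'$, there is a continuation map $\HF^a(K)\to\HF^{a'}(K')$. These maps are functorial.
\item[(F2)] Suppose that $(1-s)a+sa'\notin\Spec((1-s)K+sK')$ for all $s\in[0,1]$. Then $\HF^a(K)\cong\HF^{a'}(K')$. If in addition $K+a\le K'+a'$, the continuation map is an isomorphism.
\item[(F3)] The direct limit of $\HF^a(K)$ as $a\to\infty$ is the symplectic homology of $\R^{2n}$, which is zero.
\item[(F4)] For $a\notin\Spec(K)$, the space $\HF^a(K)$ is finite-dimensional. Up to sign, its Euler characteristic is the total fixed point index of the fixed points of action below $a$.
\end{itemize}

\medskip\noindent\textbf{Truncations.}
As in the work of Rabinowitz \cite{Rab83}, we modify the Hamiltonian at infinity. We need modifications that create no orbits of small action and that can be ordered.

\begin{definition}
An \emph{$E$-truncation} is a Hamiltonian $K\in\mathcal H$ such that $K_t=H_t$ on $\Omega_E$ and $DK_t\ge cE$ outside $\Omega_{E/2}$.
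\end{definition}

The $E$-truncations form a convex set. By \eqref{basic}, this set contains all $E'$-truncations with $E'\ge E$. Lemma~\ref{energy} shows that
\begin{equation}\label{same}
\text{an $E$-truncation and $H_t$ have the same $1$-periodic orbits of action below $cE$.}
\end{equation}
Indeed, for either Hamiltonian, such an orbit must meet $\Omega_{E/2}$ and therefore stays in $\Omega_E$.

\begin{lemma}\label{trunc}
For large $E$ there is an $E$-truncation $K^E$ such that $K^E_t\le H_t$ everywhere and $K^E_t\ge|z|^\nu$ outside $\Omega_{E/2}$. If $f=0$, it can be taken autonomous.
\end{lemma}

\begin{proof}
Choose a smooth, even, convex function $\rho$ with $\rho(s)=|s|$ for $|s|\ge1$, and put
\[
m_\pm(u,v):=\tfrac12\bigl(u+v\pm\rho(u-v)\bigr).
\]
The functions $m_+$ and $m_-$ are nondecreasing in each variable. They equal $\max$ and $\min$ where $|u-v|\ge1$, and satisfy
\[
\min-1\le m_-\le\min\le\max\le m_+ .
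\]
Since $|\rho(s)-s\rho'(s)|\le1$, the chain rule gives, for functions $u$ and $v$ of $z$,
\begin{equation}\label{chain}
D\bigl(m_\pm(u,v)\bigr)\ge\tau\,Du+(1-\tau)\,Dv-1,\qquad \tau=\partial_um_\pm(u,v)\in[0,1].
\end{equation}

Let $Q=\lambda|z|^2-E$, so that $DQ=E$. Take $\lambda$ so large that $Q\ge H_t+1$ on $\Omega_E\setminus\Omega_{E/2}$ and $Q\ge E$ outside $\Omega_{E/2}$. Define $K^E_t=H_t$ on $\Omega_{E/2}$, and outside this set put
\[
P_t:=m_-(H_t,Q),\qquad K^E_t:=m_+(P_t,|z|^\nu).
\]
By \eqref{basic}, we have $K^E_t=P_t=H_t$ on $\Omega_E\setminus\Omega_{E/2}$, so $K^E$ is smooth. Far out, $P_t\le Q\le|z|^\nu-1$, so $K^E\in\mathcal H$. Outside $\Omega_{E/2}$, monotonicity gives
\[
|z|^\nu\le K^E_t\le m_+(H_t,|z|^\nu)=H_t .
\]

It remains to bound $DK^E_t$ outside $\Omega_{E/2}$. There \eqref{basic} and \eqref{chain} give $DP_t\ge\theta E/2-1$ and $P_t\ge3E/8-1$. Wherever $|z|^\nu$ enters \eqref{chain} with nonzero weight, it is at least $P_t-1$, and hence $D|z|^\nu=\theta|z|^\nu\ge\theta(3E/8-2)$. A second application of \eqref{chain} yields $DK^E_t\ge\theta E/4=cE$ for large $E$.
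\end{proof}

By \eqref{same} and Lemma~\ref{trunc}, the set of actions of forced oscillations is closed and nowhere dense.

\subsection{Proof of Theorem~\ref{index}}

Assume that the forced oscillations form a bounded set. Fix a number $b>|\min H|$ that exceeds all their actions.

\begin{proposition}\label{vanish}
For all large $E$, every $E$-truncation $K$ satisfies $\HF^a(K)=0$ for $b\le a<cE$.
\end{proposition}

\begin{proof}
By \eqref{same}, no $E$-truncation has spectrum in $[b,cE)$. By convexity and (F2), it suffices to prove that $\HF^b(K^E)=0$.

By (F3) and (F4), there is $b'>b$ for which the map $\HF^b(K^E)\to\HF^{b'}(K^E)$ is zero. Choose $E'>E$ so large that $cE'>b'$ and $K^E=|z|^\nu$ outside $\Omega_{E'}$. Then $K^E\le K^{E'}$. Indeed, on $\Omega_{E'}$ we have $K^E\le H_t=K^{E'}$, and outside it we have $K^E=|z|^\nu\le K^{E'}$.

Both maps in
\[
\HF^b(K^E)\longrightarrow\HF^b(K^{E'})\longrightarrow\HF^{b'}(K^{E'})
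\]
are isomorphisms by (F2). For the first, all convex combinations of $K^E$ and $K^{E'}$ are $E$-truncations. For the second, $K^{E'}$ has no spectrum in $[b,b']$. By (F1), the composition also factors through $\HF^{b'}(K^E)$, so it is zero. Hence $\HF^b(K^E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
Take $E$ large. The fixed points of action below $b$ of the time-one map of $K^E$ are exactly the fixed points of $\phi$, and the two maps agree near them. Their total index is zero by (F4) and Proposition~\ref{vanish}.
\end{proof}

\subsection{Proof of Theorem~\ref{width}}

The argument below is a Floer-theoretic form of the perturbation method of \cite{BB84a}. It is not needed for Theorem~\ref{generic}.

For autonomous $K\in\mathcal H$, let $\HF^a_{S^1}(K)$ denote filtered equivariant Floer homology over $\mathbb Q$. We need two facts about it \cite{Vit99,BO17,GG20,GH18}.

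\begin{itemize}
\item[(F5)] There is an exact Gysin sequence
\[
\HF^a(K)\longrightarrow\HF^a_{S^1}(K)\xrightarrow{\ U\ }\HF^a_{S^1}(K),
\]
natural in $a$. For $a>-\min K$, the constant loops define classes $e_1,e_2,\dots$ in $\HF^a_{S^1}(K)$, also natural in $a$, with $Ue_1=0$ and $Ue_{k+1}=e_k$.
\item[(F6)] Suppose that $K<E$ on a symplectically embedded closed ball of capacity $w=\pi r^2$. If $e_k=0$ in $\HF^a_{S^1}(K)$, then $a+E\ge\lceil k/n\rceil\,w$.
\end{itemize}

Fact (F6) is the computation of the equivariant capacities of the ball. The embedding extends to a compactly supported Hamiltonian diffeomorphism, so we may assume that the ball $B$ is standard. Since $K-E$ is negative on $B$, continuation maps $\HF^a_{S^1}(K)$ to the equivariant symplectic homology of $B$ in actions below $a+E$. It sends $e_k$ to the class $[B,\partial B]\otimes[\mathbb{CP}^{k-1}]$. That class dies at the $k$th Gutt--Hutchings capacity of $B$, which equals $\lceil k/n\rceil w$ \cite{GH18}.

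\begin{proof}[Proof of Theorem~\ref{width}]
Suppose that the forced oscillations form a bounded set. Let $b$ be as above, and let $E$ be large. Apply Lemma~\ref{trunc} with $f=0$ at level $2E$, and call the resulting autonomous Hamiltonian $K^0$. Note that $b>-\min K^0$.

Choose a smooth function $\chi\colon\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$, and $|\chi'|\le2$. We claim that
\[
K_t:=K^0+\chi(H/E)\,\langle g(t),z\rangle
\]
is an $E$-truncation. Only the bound on $DK_t$ over $\Omega_{2E}\setminus\Omega_{E/2}$ needs checking. There
\[
DK_t\ge DH-\tfrac12R_f(2E)-\frac{R_f(2E)}{E}\,\langle z,\nabla H\rangle .
\]
Condition \eqref{AR} gives $\langle z,\nabla H\rangle\le\frac{2\mu}{\mu-2}DH$ and $DH\ge2cE$ on this set. Since $R_f(2E)=o(E)$, the claim follows.

Put $\delta=2R_f(2E)+1$, so that $|K-K^0|\le\delta/2$. If $a\ge b$ and $a+\delta<cE$, then the map
\begin{equation}\label{short}
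\HF^a(K^0)\longrightarrow\HF^{a+\delta}(K^0)
\end{equation}
factors through $\HF^{a+\delta/2}(K)$. By Proposition~\ref{vanish}, it is zero.

Suppose that $Ue_k=0$ at such a level $a$. By (F5), the class $e_k$ comes from $\HF^a(K^0)$, and by \eqref{short} it vanishes at level $a+\delta$. Starting from $Ue_1=0$, induction shows that $e_k$ vanishes at level $b+k\delta$, provided that $b+k\delta<cE$.

Take $k=\lfloor cE/(2\delta)\rfloor$. For large $E$, this choice is allowed and $k\ge cE/(4\delta)$. Since $K^0<E$ on the interior of $\Omega_E$, fact (F6) gives
\[
(1+c)E\ge\frac kn\,w(E)\ge\frac{cE}{4n\delta}\,w(E).
\]
By \eqref{radius}, we have $R_f(2E)\le2R_f(E)$. Hence, for all large $E$,
\[
w(E)\le\frac{4n(1+c)}{c}\bigl(4R_f(E)+1\bigr).
\]
As $w(E)\to\infty$, this contradicts the hypothesis.
\end{proof}

\section{Step 2: Friction}

\begin{proof}[Proof of Theorem~\ref{friction}]
If the forced oscillations form an unbounded set, choose an unbounded sequence of them and take $\kappa_j=0$. By Lemma~\ref{energy}, a subsequence satisfies $\min_tH(z_j(t))\to\infty$. We may therefore assume that they form a bounded set, so that Theorem~\ref{index} applies.

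By \eqref{basic}, outside a compact set we have
\begin{equation}\label{radial}
\langle z,\nabla H_t\rangle=2DH_t+2H_t\ge2H_t>0 .
\end{equation}
Let $H_0$ denote $H_t$ at time $t=0$. For large $E$, the set $W=\{H_0\le E\}$ is star-shaped, with boundary transverse to the rays from the origin. In particular, it is homeomorphic to a closed ball. Its interior contains all fixed points of $\phi$. Put
\[
\Delta:=\|\dot g\|\,R(4E)+1=O(E^{1/\mu}),
\]
and take $E$ so large that $\Delta<E/2$.

Let $z$ solve \eqref{damped} with $\kappa\ge0$ and $z(0)\in W$, and write $h(t)=H_t(z(t))$. Whenever $h(t)\le2E$, we have $z(t)\in\Omega_{4E}$. Together with \eqref{radial}, this gives
\begin{equation}\label{hdot}
\dot h=\langle\dot g,z\rangle-\kappa\langle z,\nabla H_t\rangle<\Delta-\kappa E
\qquad\text{whenever }E/2\le h\le2E .
\end{equation}
Consequently $h<2E$ on $[0,1]$, and the solution exists on this interval. The time-one maps $\phi_\kappa$ of \eqref{damped} thus form a continuous family on $W$, with $\phi_0=\phi$.

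For $\kappa=\Delta/E$, inequality \eqref{hdot} says that $h$ strictly decreases while it lies in $[E/2,2E]$. Hence $\phi_{\Delta/E}$ maps $W$ into its interior, and its fixed point index there is one. By Theorem~\ref{index}, the index of $\phi_0$ on the interior of $W$ is zero. Homotopy invariance of the index now provides $\kappa\in[0,\Delta/E]$ such that $\phi_\kappa$ has a fixed point on $\partial W$.

Let $z$ be the corresponding $1$-periodic solution. We have $h(1)=E$, and $\dot h<E/2$ in the range covered by \eqref{hdot}. Therefore $h>E/2$ on all of $[0,1]$, and \eqref{basic} gives $\min_tH(z(t))\ge2E/5$. Finally, $z$ stays in $\Omega_{4E}$, so
\[
\kappa\|z\|\le\frac{\Delta\,R(4E)}{E}=O(E^{2/\mu-1}).
\]
Letting $E\to\infty$ proves the theorem.
\end{proof}

\section{Step 3: Lagrangian immersions}

We begin with a finite-dimensional lemma. Its proof adapts the farthest-point argument from the theory of relative nullity; compare Chern and Kuiper \cite{CK52}.

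\begin{lemma}\label{lag}
Let $V$ be a finite-dimensional Euclidean space, and let
\[
\iota=(u,p)\colon L\to V\times V=T^*V
\]
be a smooth Lagrangian immersion. If $u^{-1}(0)$ is compact and nonempty, then each of its neighborhoods contains a point where $\dd u$ is invertible.
\end{lemma}

\begin{proof}
Suppose that $\dd u$ is singular everywhere on a relatively compact open set $O\supset u^{-1}(0)$. Give $L$ the induced metric, and let $\II$ be its second fundamental form. Since $\iota$ is Lagrangian, the tensor
\[
T(\xi,\eta,\zeta):=\omega\bigl(\II(\xi,\eta),\dd\iota(\zeta)\bigr)
\]
is totally symmetric, and $T(\xi,\eta,\cdot)=0$ implies $\II(\xi,\eta)=0$.

We claim that at every point of $O$ there is a unit vector $\xi$ with
\begin{equation}\label{flat}
\dd u(\xi)=0,\qquad \II(\xi,\xi)=0 .
\end{equation}
Consider first a point near which $\dd u$ has constant rank. Choose a local unit vector field $\xi$ in $\ker\dd u$. Then $\dd\iota(\xi)$ takes values in the fixed Lagrangian subspace $0\times V$, and so do its derivatives. For every tangent vector $\eta$, it follows that
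\[
T(\eta,\xi,\xi)=\omega\bigl(\partial_\eta(\dd\iota(\xi)),\dd\iota(\xi)\bigr)=0 .
\]
By symmetry, $\II(\xi,\xi)=0$. The rank of $\dd u$ is lower semicontinuous, so it is locally constant on a dense set. Taking limits of unit vectors proves the claim at the remaining points.

The function $|u|$ is bounded away from zero on the compact set $\partial O$. For a sufficiently large constant $M$, the function $|p|^2-M|u|^2$ therefore attains its maximum over $\overline O$ at a point $x\in O$. Take $\xi\in T_xL$ satisfying \eqref{flat}, and let $\gamma$ be the geodesic of $L$ with $\dot\gamma(0)=\xi$. Then $\iota\circ\gamma$ has zero acceleration at time $0$. Hence
\[
\frac{\dd^2}{\dd s^2}\Big|_{s=0}\bigl(|p|^2-M|u|^2\bigr)(\gamma(s))
=2|\dd p(\xi)|^2-2M|\dd u(\xi)|^2=2,
\]
which is impossible at a maximum.
\end{proof}

\subsection{Proof of Theorem~\ref{persist}}

Consider the smooth map
\[
G\colon C^1(S^1,\R^{2n})\to C^0(S^1,\R^{2n}),\qquad G(z):=-J\dot z-\nabla H(z).
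\]
A loop $z$ solves \eqref{forced} exactly when $G(z)=-Jf$. Its action is then
\begin{equation}\label{S}
\mathcal S(z):=\int_0^1\Bigl(DH(z)-\tfrac12\langle G(z),z\rangle\Bigr)\dd t,
\end{equation}
which is a continuous function on $C^1$. The derivative $\dd G(z)=-J\partial_t-H''(z)$ is Fredholm of index zero and symmetric for the $L^2$ product. Its range is therefore the $L^2$-orthogonal complement of its kernel in $C^0$. It is invertible exactly when $z$ is nondegenerate.

\begin{proof}[Proof of Theorem~\ref{persist}]
Put $g=-Jf$, and let $a>N$ be the action of a forced oscillation. By Step~1, there are numbers $N<a_1<a<a_2$ such that neither $a_1$ nor $a_2$ is the action of a forced oscillation. The set
\[
Z:=\{z\in G^{-1}(g): a_1<\mathcal S(z)<a_2\}
\]
is then nonempty and compact.

Let $V$ be the space of $\R^{2n}$-valued trigonometric polynomials of degree at most $d$, with the $L^2$ product. For a fixed $z$ and large $d$, no nonzero element of $\ker\dd G(z)$ is orthogonal to $V$. Equivalently,
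\begin{equation}\label{transverse}
\operatorname{im}\dd G(z)+V=C^0(S^1,\R^{2n}).
\end{equation}
This condition is open in $z$, so one value of $d$ works on all of $Z$. Let $L$ be the set of $z\in G^{-1}(g+V)$ that satisfy \eqref{transverse} and $a_1<\mathcal S(z)<a_2$. It is a smooth manifold of dimension $\dim V$. Define $u,p\colon L\to V$ by
\[
u(z):=G(z)-g,\qquad p(z):=\operatorname{pr}_Vz,
\]
where $\operatorname{pr}_V$ is the orthogonal projection.

The map $(u,p)$ is an immersion. Indeed, a vector in its kernel lies in $\ker\dd G(z)$ and is orthogonal to $V$, so it is zero. The immersion is Lagrangian because, for $\xi,\eta\in T_zL$, the expression
\[
\langle\dd u(\xi),\dd p(\eta)\rangle_{L^2}=\langle\dd G(z)\xi,\eta\rangle_{L^2}
\]
is symmetric in $\xi$ and $\eta$.

Since $u^{-1}(0)=Z$, Lemma~\ref{lag} gives points $z\in L$ with $u(z)$ arbitrarily small and $\dd u$ invertible. We have $\ker\dd G(z)\subset T_zL$, and hence $\ker\dd G(z)=\ker\dd u=0$. Thus $z$ is a nondegenerate forced oscillation for the forcing $f+Ju(z)$, and its action exceeds $N$. As $V$ is a finite-dimensional space of smooth functions, this forcing can be taken arbitrarily $C^\infty$-close to $f$.
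\end{proof}

\subsection{Proof of Theorem~\ref{generic}}

For $N\in\mathbb N$, let $\mathcal U_N\subset C^0(S^1,\R^{2n})$ be the set of forcings that have a nondegenerate forced oscillation of action greater than $N$. It is open, by the inverse function theorem applied to $G$.

To prove density, it suffices to approximate a given smooth $f$. Take $\kappa_j$ and $z_j$ from Theorem~\ref{friction}. The forcings $f_j=f-\kappa_jz_j$ are smooth and converge uniformly to $f$, and $z_j$ is a forced oscillation for $f_j$. For large $j$, equations \eqref{AR} and \eqref{S} give
\[
\mathcal S(z_j)\ge\int_0^1\Bigl(\bigl(\tfrac\mu2-1\bigr)H(z_j)-\tfrac12\|f_j\|\,|z_j|\Bigr)\dd t .
\]
The right-hand side tends to infinity, since $\min_tH(z_j(t))\to\infty$ and $|z|=o(H)$. By Theorem~\ref{persist}, the forcing $f_j$ lies in the closure of $\mathcal U_N$ for all large $j$. Hence so does $f$.

By Baire's theorem, $\bigcap_N\mathcal U_N$ is a dense $G_\delta$ set. Every forcing in it has nondegenerate forced oscillations of arbitrarily large action. For a fixed forcing, \eqref{S} is bounded on bounded sets of solutions, so these oscillations form an unbounded set. \qed

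\begin{thebibliography}{BB84b}

\bibitem[AR73]{AR73}
A.~Ambrosetti and P.~H. Rabinowitz.
Dual variational methods in critical point theory and applications.
\emph{J. Funct. Anal.}, 14:349--381, 1973.

\bibitem[AY78]{AY78}
J.~C. Alexander and J.~A. Yorke.
Global bifurcations of periodic orbits.
\emph{Amer. J. Math.}, 100:263--292, 1978.

\bibitem[Bah81]{Bah81}
A.~Bahri.
Topological results on a certain class of functionals and application.
\emph{J. Funct. Anal.}, 41:397--427, 1981.

\bibitem[BB84a]{BB84a}
A.~Bahri and H.~Berestycki.
Forced vibrations of superquadratic Hamiltonian systems.
\emph{Acta Math.}, 152:143--197, 1984.

\bibitem[BB84b]{BB84b}
A.~Bahri and H.~Berestycki.
Existence of forced oscillations for some nonlinear differential equations.
\emph{Comm. Pure Appl. Math.}, 37:403--442, 1984.

\bibitem[BO17]{BO17}
F.~Bourgeois and A.~Oancea.
$S^1$-equivariant symplectic homology and linearized contact homology.
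\emph{Int. Math. Res. Not.}, 2017(13):3849--3937, 2017.

\bibitem[BPS03]{BPS03}
P.~Biran, L.~Polterovich, and D.~Salamon.
Propagation in Hamiltonian dynamics and relative symplectic homology.
\emph{Duke Math. J.}, 119:65--118, 2003.

\bibitem[CK52]{CK52}
S.-S. Chern and N.~H. Kuiper.
Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space.
\emph{Ann. of Math.}, 56:422--430, 1952.

\bibitem[FH94]{FH94}
A.~Floer and H.~Hofer.
Symplectic homology I. Open sets in $\mathbb C^n$.
\emph{Math. Z.}, 215:37--88, 1994.

\bibitem[GG20]{GG20}
V.~L. Ginzburg and B.~Z. G\"urel.
Lusternik--Schnirelmann theory and closed Reeb orbits.
\emph{Math. Z.}, 295:515--582, 2020.

\bibitem[GH18]{GH18}
J.~Gutt and M.~Hutchings.
Symplectic capacities from positive $S^1$-equivariant symplectic homology.
\emph{Algebr. Geom. Topol.}, 18:3537--3600, 2018.

\bibitem[HZ94]{HZ94}
H.~Hofer and E.~Zehnder.
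\emph{Symplectic invariants and Hamiltonian dynamics}.
Birkh\"auser, 1994.

\bibitem[Lon90]{Lon90}
Y.~Long.
Periodic solutions of perturbed superquadratic Hamiltonian systems.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 17:35--77, 1990.

\bibitem[Rab83]{Rab83}
P.~H. Rabinowitz.
Periodic solutions of large norm of Hamiltonian systems.
\emph{J. Differential Equations}, 50:33--48, 1983.

\bibitem[SZ92]{SZ92}
D.~Salamon and E.~Zehnder.
Morse theory for periodic solutions of Hamiltonian systems and the Maslov index.
\emph{Comm. Pure Appl. Math.}, 45:1303--1360, 1992.

\bibitem[Vit99]{Vit99}
C.~Viterbo.
Functors and computations in Floer homology with applications, I.
\emph{Geom. Funct. Anal.}, 9:985--1033, 1999.

\end{thebibliography}
\end{document}
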